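\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem*{convention*}{Convention}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
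\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Digital sequences along Cantor sets]{On digital sequences along Cantor sets\\ in an independent base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Thue--Morse sequence is balanced, with a power saving, on the sums of distinct powers of $3$. More generally, a $q$-multiplicative or $q$-automatic sequence of Gelfond type has power saving cancellation, against all polynomial phases, on every $p$-automatic set of positive dimension, provided that $p$ and $q$ are multiplicatively independent. The dimension may be arbitrarily small, and several bases $q$ may be present at once. This settles the analogue of Gelfond's first problem for every set of integers with missing digits in an independent base, and gives weighted ergodic theorems along such sets.
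\end{abstract}

\maketitle

\section{Introduction}

For an integer $q\ge2$, a sequence $f\colon\NN_0\to\CC$ of unit modulus is \emph{$q$-multiplicative} if $f(\sum_j a_jq^j)=\prod_j f(a_jq^j)$ for all choices of digits $0\le a_j<q$. A complex sequence is \emph{$q$-automatic} if a finite automaton computes its $n$-th term from the base $q$ digits of $n$. We call sequences of either kind \emph{$q$-digital}. A sequence $f$ is of \emph{Gelfond type} if for some $c>0$
\begin{equation}\label{eq:gelfond}
 \sup_{\theta\in\RR}\abs{\EE_{n<N}f(n)e(n\theta)}\ll N^{-c},
\end{equation}
where $e(x)=e^{2\pi ix}$. If $s_q$ denotes the sum of digits, then $e(\alpha s_q(n))$ has this property whenever $(q-1)\alpha\notin\ZZ$; see \cite{Gel} or \cite[Prop.~6.1]{FK}. This includes the Thue--Morse sequence $(-1)^{s_2(n)}$. Fan and Konieczny \cite{FK} proved that a $q$-multiplicative sequence of Gelfond type is Gowers uniform of every order, and Byszewski, Konieczny and M\"ullner \cite{BKM} did the same for automatic sequences.

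The questions that Gelfond asked in \cite{Gel} concern two further aspects of pseudorandomness. One is independence between different bases. For coprime bases it was established by B\'esineau \cite{Bes} and, with a power saving, by Kim \cite{Kim}. The other is cancellation along thin subsequences. Mauduit and Rivat treated the squares and the primes \cite{MR09,MR10}, and Spiegelhofer treated almost all very sparse arithmetic progressions \cite{Sp20} and the cubes \cite{Sp23}. Recently M\"ullner and Shubin \cite{MS} dealt with the primes and with almost all sparse progressions in any number of coprime bases. They also report a claimed solution for polynomials of every degree.

The two aspects meet when the thin subsequence is itself defined by digits in another base. Given $p\ge2$ and $\cD\subset\{0,\dots,p-1\}$ with $\abs{\cD}\ge2$, let $\cC_{p,\cD}$ be the \emph{Cantor set} of positive integers all of whose base $p$ digits lie in $\cD$. It has about $N^{\log\abs{\cD}/\log p}$ elements below $N$. Its distribution in residue classes, and that of $s_p$ on it, can be studied through the product formula for its Fourier transform \cite{EMS,BFLMR}. In the spirit of the theorems of Cassels \cite{Cas} and Schmidt \cite{Sch}, one expects its elements to look random in any base $q$ which is \emph{multiplicatively independent} of $p$, meaning that $\log p/\log q$ is irrational. The transversality theorems of Shmerkin \cite{Shm} and Wu \cite{Wu}, and their integer versions \cite{GMR}, confirm this at the level of dimension. However, dimension is blind to a statistic such as the parity of $s_2(n)$, which is sensitive to every single digit.

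Fourier analysis bounds $\abs{\sum_{n\in\cC_{p,\cD},\,n<N}f(n)}$ by the product of $\sup_\theta\abs{\sum_{n<N}f(n)e(n\theta)}$ and the $L^1$ norm of an exponential sum over the Cantor set. This suffices when $p$ is large and few digits are missing. But the first factor is at least $N^{1/2}$ for unimodular $f$ and the second is at least $1$, so nothing is gained in dimension $\le1/2$. For the Thue--Morse sequence the first factor is as large as $N^{\log3/\log4}$, and the bound is already worse than trivial on $\cC_{3,\{0,1\}}$. We know of no earlier proof that there is any cancellation in this case. Our first theorem covers all Cantor sets.

\begin{alphatheorem}\label{thm:A}
Let $p,q_1,\dots,q_r\ge2$ be pairwise multiplicatively independent integers, and let $\cC=\cC_{p,\cD}$ with $\abs{\cD}\ge2$. For $1\le t\le r$, let $m_t\ge1$ be coprime to $q_t-1$. Then there is $c>0$ such that for all integers $a_1,\dots,a_r$,
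\[
 \frac{\#\{n\in\cC\cap[N] : s_{q_t}(n)\equiv a_t \bmod m_t\text{ for all }t\}}{\abs{\cC\cap[N]}}
 =\frac1{m_1\cdots m_r}+O(N^{-c}).
\]
\end{alphatheorem}

Independence cannot be omitted, since $s_2$ is even on $\cC_{4,\{0,3\}}$. Neither the sum of digits nor the shape of the Cantor set matters, though. Say that $\cA\subset\NN_0$ has \emph{positive dimension} if $\abs{\cA\cap[N]}\ge N^\delta$ for some $\delta>0$ and all large $N$. An automatic set without this property has only $(\log N)^{O(1)}$ elements below $N$.

\begin{alphatheorem}\label{thm:B}
Let $p,q_1,\dots,q_r\ge2$ be pairwise multiplicatively independent integers and let $\cA$ be a $p$-automatic set of positive dimension. Let $f=f_1\cdots f_r$, where each $f_t$ is $q_t$-digital and $f_1$ is of Gelfond type. Then for each $d\ge1$ there is $c>0$ such that
\[
 \sup_{\substack{P\in\RR[x]\\ \deg P\le d}}\abs{\EE_{n\in\cA\cap[N]}f(n)e(P(n))}\ll N^{-c}.
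\]
\end{alphatheorem}

For $\cA=\NN_0$, $r=1$ and $q_1$-multiplicative $f$, this is \cite[Thm.~A]{FK}. We deduce Theorem \ref{thm:B} from the following estimate, which is our main result. In it the base of the Cantor set need not be an integer, and the digits may have different distributions.

\begin{alphatheorem}\label{thm:C}
Let the real number $\lambda>1$ and the integers $q_1,\dots,q_r\ge2$ be pairwise multiplicatively independent, and let $(u_i)_{i\ge0}$ be positive integers with $u_{i+1}/u_i\to\lambda$. Let $f=f_1\cdots f_r$, where each $f_t$ is $q_t$-digital and $f_1$ is of Gelfond type. For all $H,d\in\NN$ and $\alpha\in(0,1)$ there are $\kappa,c>0$ with the following property.

Suppose that $X_0,\dots,X_{L-1}$ are independent random variables with values in $[H]$, and that
\begin{equation}\label{eq:spread}
 \max_a\PP(X_i=a)\le1-\alpha
\end{equation}
for all but at most $\kappa L$ indices $i$. Then
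\[
 \abs{\EE\, f\Big(m+\sum_{i<L}X_iu_i\Big)\,e\big(P(X_0,\dots,X_{L-1})\big)\prod_{i<L}w_i(X_i)}\ll e^{-cL},
\]
uniformly in the laws of the $X_i$, in $m\in\NN_0$, in real polynomials $P$ of degree at most $d$, and in functions $w_i\colon[H]\to\CC$ with $\abs{w_i}\le1$.
\end{alphatheorem}

For instance, the Thue--Morse sequence is balanced on the subset sums of the Fibonacci numbers $F_{100i}$, $i\ge1$. The exponents that we obtain are very small, and we make no attempt to compute them.

Here is a sketch of the proof. We cut the base $q_t$ expansions into long blocks of bounded length and sort the blocks cyclically into $k$ classes. We remove $k-1$ classes by as many applications of the Cauchy--Schwarz inequality, and a Gowers norm appears in the last class. Removal of digits by differencing goes back to Mauduit and Rivat \cite{MR09}, and its iteration up to a Gowers norm is due to Spiegelhofer \cite{Sp20}. On a Cantor set this plan meets an obstacle. To remain inside the set we use differences with disjoint sets of digits. If the digit positions are shared out in advance, then all the differences together carry no more entropy than the Cantor set does, and this is too little to remove all the blocks.

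We overcome this by letting each difference change only about $L/k$ digits, at \emph{random} positions. The choice of positions carries entropy of order $(L/k)\log k$, while removing one class costs $O(L/k)$. So there is enough entropy once $k$ is large, however small the dimension is. To exploit it we have to know how the $u_i$ look in base $q_t$, and almost nothing is known about their middle digits. We arrange the argument so that only upper bounds are needed. These are proved one scale at a time, and the unknown digits enter as arbitrary phases in Bessel's inequality (Proposition \ref{prop:l1}). The leading digits are governed by a rotation of a torus, and this is the only place where independence of the bases is used (Proposition \ref{prop:transversal}).

Finally, Theorem \ref{thm:B} extends the weighted ergodic theorem \cite[Thm.~C]{FK} to thin sets of times.

\begin{alphatheorem}\label{thm:D}
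Let $\cA$ and $f$ be as in Theorem \ref{thm:B}, and let $P$ be a polynomial with $P(\NN_0)\subset\NN_0$. If $T$ preserves a probability measure $\mu$ and $F\in L^\rho(\mu)$ with $\rho>1$, then
\[
 \lim_{N\to\infty}\EE_{n\in\cA\cap[N]}f(n)F(T^{P(n)}x)=0\quad\text{for $\mu$-almost every }x.
\]
\end{alphatheorem}

\subsection*{Notation}
We put $\NN_0=\NN\cup\{0\}$, $[N]=\{0,\dots,N-1\}$ and $\TT=\RR/\ZZ$. For real $x$, the fractional part is $\{x\}$ and the distance to $\ZZ$ is $\norm{x}$. The symbol $\EE$ denotes either an average over a finite set or an expectation. Both $X\ll Y$ and $X=O(Y)$ mean that $\abs{X}\le CY$ for a constant $C$. We write $\Delta_hg(x)=g(x+h)\overline{g(x)}$, and call $g$ \emph{$1$-bounded} if $\abs{g}\le1$. The Fej\'er kernel is $\Phi_N(y)=\sum_{\abs{\nu}<N}(1-\abs{\nu}/N)e(\nu y)\ge0$.

\section{Background}

\subsection*{Gowers norms}
For a function $g$ on a compact abelian group $G$, the norm of order $s\ge2$ is given by
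\[
 \norm{g}_{U^s(G)}^{2^s}=\int_{G^{s+1}}\Delta_{y_1}\cdots\Delta_{y_s}g(x)\,dx\,dy_1\cdots dy_s.
\]
The norm $\norm{g}_{U^s[N]}$ is defined by the same expression, averaged over those integers $x,y_1,\dots,y_s$ for which $x+\omega\cdot y\in[N]$ for all $\omega\in\{0,1\}^s$. We use the following standard facts \cite{Tao}. If the $2^s$ copies of $g$ are replaced by arbitrary translates of $g$, then the integral does not increase in modulus, by the Gowers--Cauchy--Schwarz inequality. The same holds for the corresponding sum over $\ZZ^{s+1}$. Each Fourier coefficient of $g$ is at most $\norm{g}_{U^2(G)}$ in modulus. Lastly, for $1$-bounded $g$,
\begin{equation}\label{eq:U2}
 \norm{g}_{U^2[N]}\ll\sup_\theta\abs{\EE_{n<N}g(n)e(n\theta)}^{1/2}.
\end{equation}

We need two results on digital sequences.

\begin{theorem}[{\cite[Thm.~B]{FK}}]\label{thm:FK}
For $q,s\ge2$ there are $C,c>0$, depending only on $q$ and $s$, such that $\norm{f}_{U^s[N]}\le C\norm{f}_{U^2[N]}^c$ for all $q$-multiplicative $f$ and all $N$.
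\end{theorem}

\begin{theorem}[{\cite[Thm.~A and Sec.~2]{BKM}}]\label{thm:BKM}
Let $f$ be an automatic sequence such that $\EE_{n<N}f(n)g(n)\to0$ for every periodic $g$. For each $s\ge2$ there is $c>0$ such that $\norm{f1_R}_{U^s[N]}\ll N^{-c}$, uniformly over arithmetic progressions $R\subset[N]$.
\end{theorem}

The hypothesis of Theorem \ref{thm:BKM} follows from \eqref{eq:gelfond}.

\subsection*{Functions of blocks of digits}
To $\varphi\colon[M]\to\CC$ we attach the step function $\varphi^*(y)=\varphi(\floor{M\{y\}})$ on $\TT$. Thus $\varphi(\floor{n/Q}\bmod M)=\varphi^*(n/(QM))$.

\begin{lemma}\label{lem:smooth}
Let $\varphi\colon[M]\to\CC$ be $1$-bounded, let $D\in\NN$, and put $\tilde\varphi=\varphi^**\Phi_{D^2M}$. Then $\tilde\varphi$ is a $1$-bounded trigonometric polynomial of degree less than $D^2M$, and
\begin{gather}
 \abs{\varphi^*(y)-\tilde\varphi(y)}\ll D^{-1}\big(1+\Phi_D(My)\big)\quad\text{for all }y,\label{eq:error}\\
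 \norm{\tilde\varphi}_{U^s(\TT)}\ll_s\norm{\varphi}_{U^s[M]}.\label{eq:transfer}
\end{gather}
\end{lemma}

\begin{proof}
The first assertion is clear. Since $\varphi^*$ is constant within distance $\norm{My}/M$ of $y$, the decay of the Fej\'er kernel bounds the left side of \eqref{eq:error} by $O(1/(D^2\norm{My}))$. This is enough if $\norm{My}\ge1/(2D)$. Otherwise $\Phi_D(My)\gg D$ and \eqref{eq:error} is trivial.

As $\tilde\varphi$ is an average of translates of $\varphi^*$, we have $\norm{\tilde\varphi}_{U^s(\TT)}\le\norm{\varphi^*}_{U^s(\TT)}$. In the integral defining the latter norm, fix the fractional parts of $Mx,My_1,\dots,My_s$. What remains is a Gowers average of translates of $\varphi$ on $\ZZ/M\ZZ$. Hence $\norm{\varphi^*}_{U^s(\TT)}\le\norm{\varphi}_{U^s(\ZZ/M\ZZ)}$.

Now represent the vertices of a parallelepiped in $\ZZ/M\ZZ$ by elements of $[M]$. They can be written uniquely as $x+\omega\cdot y-c_\omega M$ with integers $x,y_i,c_\omega$, where $c_\omega=0$ if $\omega$ has at most one non-zero entry. Here $c_\omega=O_s(1)$. For each of the $O_s(1)$ choices of $(c_\omega)$, the sum over $x$ and $y$ is a Gowers sum of translates of $\varphi1_{[M]}$ on $\ZZ$. It is therefore $O_s(M^{s+1}\norm{\varphi}_{U^s[M]}^{2^s})$, and \eqref{eq:transfer} follows.
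\end{proof}

A small proportion of the blocks will be handled by brute force, using an estimate of a kind familiar from work on prescribed digits \cite{Bou}.

\begin{lemma}\label{lem:sharp}
Let $G\colon\NN_0\to\CC$ be $1$-bounded and depend only on $\ell\ge1$ disjoint blocks of consecutive base $q$ digits. Suppose that each block takes at most $M$ values and lies among the lowest $n$ digits. Then $G(x)=\sum_\theta c_\theta e(\theta x)$, a finite sum with $\sum_\theta\abs{c_\theta}\le(C_qM(1+n/\ell))^\ell$.
\end{lemma}

\begin{proof}
We may assume that the highest block ends at position $n-1$. The positions in $[n]$ outside the blocks form $\ell$ intervals $[a_i,a_i+b_i)$, possibly empty. Let $M'\le M^\ell$ be the number of joint values of the blocks, and consider the indicator function of one joint value on $\ZZ/q^n\ZZ$. Its Fourier coefficient at $\nu\in[q^n]$ has modulus
\[
 \frac1{M'}\prod_{i=1}^\ell\abs{\EE_{y<q^{b_i}}e(\nu y/q^{n-a_i})}.
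\]
The $i$-th factor involves only the lowest $n-a_i$ digits of $\nu$. Its sum over the highest $b_i$ of these digits is $O_q(1+b_i)$, by the usual bound for the Dirichlet kernel. Sum over all digits of $\nu$, from the highest to the lowest. The digits not accounted for in this way contribute the factor $M'$. So the total is at most $\prod_iC_q(1+b_i)\le(C_q(1+n/\ell))^\ell$. Finally, $G$ is a combination of $M'$ such indicator functions with $1$-bounded coefficients.
\end{proof}

\subsection*{Lacunary sums}
The next lemma is a classical application of Riesz products.

\begin{lemma}\label{lem:lacunary}
For $\lambda>1$ and $\e\in(0,1)$ there is $c_1>0$ such that the set
\[
 \Big\{\tau\in\RR:\abs{\EE_{i<n}e(\lambda^i\tau)}\ge\e/2\Big\}
\]
has measure $O_{\lambda,\e}(e^{-c_1n})$ in each interval of length $1$.
\end{lemma}

\begin{proof}
Choose $g\in\NN$ with $\lambda^g\ge3$. For each $\tau$ in the set there are a residue class $I\subset[n]$ modulo $g$ and $\zeta\in\{\pm1,\pm\sqrt{-1}\}$ such that $\EE_{i\in I}\Re\zeta e(\lambda^i\tau)\ge\e/4$. Since $\log(1+x)\ge x-x^2$ for $\abs{x}\le1/2$, the positive function
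\[
 \prod_{i\in I}\Big(1+\frac\e8\Re\zeta e(\lambda^i\tau)\Big)
\]
is at least $\exp(\e^2\abs{I}/64)$ at such $\tau$. Its constant term is $1$, and its other frequencies have modulus at least $1/2$. Integrate it against a non-negative majorant of the given interval which has integral $O(1)$ and Fourier transform supported in $(-1/2,1/2)$. The result is $O(1)$, and Markov's inequality finishes the proof.
\end{proof}

\section{Transversality}

\begin{convention*}
In Sections 3 to 5 the data of Theorem \ref{thm:C} are fixed. We use two integer parameters $K$ and $D$. The first is fixed in Section 4, and the second is always large in terms of all fixed quantities. Implied constants, and constants denoted by $C$, may depend on the data and on $K$, but never on $D$ or $L$.
\end{convention*}

Put $B=\lambda^D$. Let $Q_{t,0}=1$, and for $j\ge1$ let $Q_{t,j}$ be the largest power of $q_t$ not exceeding $u_{jD}$. Put $M_{t,j}=Q_{t,j+1}/Q_{t,j}$. We have $u_{i+D}/u_i=\lambda^{D+o(D)}$ as $D\to\infty$, uniformly in $i$, so
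\begin{equation}\label{eq:M}
 B^{1/2}\le M_{t,j}\le B^2\quad\text{for all }t,j.
\end{equation}
The $j$-th block of digits of $n$ in base $q_t$ is
\[
 \pi_{t,j}(n)=\floor{n/Q_{t,j}}\bmod M_{t,j}.
\]
We refer to the index $j$ itself as a \emph{block}. For $b\ge0$, the \emph{sector} $b$ consists of the blocks $j$ with $bK\le j<(b+1)K$. The terms $u_i$ of the corresponding size are those with $i$ in
\[
 I_b=\{i: bKD\le i<(b+1)KD\}.
\]

Call the sector $b$ \emph{$\e$-transversal} if the following holds. Let $j,j'$ be blocks in the sectors $b-5,\dots,b-2$, and let
\[
 \theta_t=\frac{\nu_t}{Q_{t,j+1}}+\frac{\nu_t'}{Q_{t,j'+1}}\qquad(1\le t\le r),
\]
where $\nu_t,\nu_t'$ are integers of modulus at most $B^3$. Then either all $\theta_t$ are zero, or
\[
 \abs{\EE_{i\in I_b}e\big((\theta_1+\dots+\theta_r)u_i\big)}\le\e.
\]
Most sectors have this property. As is customary in problems with two bases (compare \cite{Shm,Wu}), we prove this by passing from a statement about typical dilations to the orbit of a rotation.

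\begin{proposition}\label{prop:transversal}
For each $\e\in(0,1)$ there is $K_0(\e)$ such that, for fixed $K\ge K_0(\e)$, the upper density of the sectors which are not $\e$-transversal tends to $0$ as $D\to\infty$.
\end{proposition}

\begin{proof}
Put $n=KD$ and $x(b)=(\{\log_{q_t}u_{bn}\})_{t\le r}$. For $\theta=\theta_1+\dots+\theta_r$ as in the definition, we have
\[
 \theta u_{bn}=\sum_tc_tq_t^{x_t(b)},\qquad c_t=\theta_tQ_{t,bK}=\nu_tq_t^{e_t}+\nu_t'q_t^{e_t'},
\]
with integers $0\le e_t,e_t'\ll n$. Thus the non-zero vectors $(c_t)$ that occur lie in a set $\Gamma\subset\ZZ^r\setminus\{0\}$ which does not depend on $b$ and has at most $B^{7r}$ elements. Their entries are of size $e^{O(n)}$. Now $u_{bn+i}/u_{bn}\to\lambda^i$ as $b\to\infty$. So if $b$ is large and is not $\e$-transversal, then $x(b)$ lies in the closed set $\cE\subset\TT^r$ which is the image of
\[
 \bigcup_{(c_t)\in\Gamma}\Big\{x\in[0,1]^r:\Big|\EE_{i<n}e\Big(\lambda^i\sum_tc_tq_t^{x_t}\Big)\Big|\ge\e/2\Big\}.
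\]

Let $\beta=(\log_{q_t}\lambda)_{t\le r}\in\TT^r$, and let $G$ be the identity component of the closure of $\ZZ\beta$. Each coordinate of $\beta$ is irrational, so the Lie algebra of $G$ is a rational subspace which lies in no coordinate hyperplane. Fix a vector $v\in\ZZ^r$ in it with all $v_t\ne0$. Since $x(b+1)-x(b)\to n\beta$ in $\TT^r$, every weak limit of the empirical measures of $(x(b))_b$ is invariant under translation by $n\beta$, and hence under $G$. It is therefore enough to bound, uniformly in $x\in\TT^r$, the measure of the set of $y\in[0,1]$ with $x+yv\in\cE$.

Fix $x$ and $(c_t)\in\Gamma$. Apart from finitely many points, $[0,1]$ is a union of $O(1)$ intervals on which
\[
 g(y):=\sum_tc_tq_t^{\{x_t+yv_t\}}=\sum_tC_te^{a_ty},\qquad a_t=v_t\log q_t,
\]
with constant $C_t$. The $a_t$ are non-zero, and they are distinct because the $q_t$ are pairwise multiplicatively independent. At each $y$, one of the terms has modulus at least $1$. Inverting a Vandermonde matrix gives $\max_{1\le i\le r}|g^{(i)}(y)|\gg1$. Also, every derivative of $g$ has fewer than $r$ zeros in each interval. After subdividing into $O(1)$ intervals, we may thus assume that $g'$ is monotone and of constant sign, and that a single derivative of order between $1$ and $r$ is $\gg1$ in modulus throughout.

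Let $c_1$ be given by Lemma \ref{lem:lacunary} and put $\delta=e^{-c_1n/2}$. By van der Corput's sublevel set estimate, $\abs{g'}\le\delta$ only on a set of measure $O(\delta^{1/r})$. The rest splits into $O(n)$ intervals, on each of which $\sigma\le\abs{g'}\le2\sigma$ for some $\sigma\ge\delta$. The image of such an interval has length at most $2\sigma$. So the points which $g$ sends to the set in Lemma \ref{lem:lacunary} have measure $\ll(\sigma+1)\delta^2/\sigma\ll\delta$.

Summing over $\Gamma$, we bound the upper density in question by $O(B^{7r}ne^{-c_1n/(2r)})$. This tends to $0$ as $D\to\infty$ provided that $c_1K>14r^2\log\lambda$, and $c_1$ depends only on $\lambda$ and $\e$.
\end{proof}

\section{Sparse differences}

We now fix the constants. Put $\gamma=\alpha/(4H^2)$. Choose $\eta>0$ with $(21\eta)^{\gamma/28}\le\lambda^{-7r}$, and put $\e=\eta^2\gamma^2/8$. Then choose $K\ge\max(K_0(\e),\eta^{-2},d)$ so large that $(3/4)^{\gamma K/4}\le\lambda^{-6r}$. Finally, set
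\[
 k=7K,\qquad R=\floor{\gamma D/28},\qquad Z=2^kD^2.
\]

Throughout this section we are given a finite set of $\e$-transversal sectors, which we call \emph{good}. A block in the sector $b$ is called \emph{good} if the sectors $b+2,\dots,b+5$ are all good.

A \emph{cube} consists of an integer $m$ and, for every good sector $b$, a set $V_b\subset I_b$ and an integer $1\le a_b\le H$. Its \emph{width} is $\min_b\abs{V_b}$. We write $V=\bigcup_bV_b$ and $v_i=a_bu_i$ for $i\in V_b$, and we put
\[
 S(\xi)=m+\sum_{i\in V}\xi_iv_i\qquad(\xi\in\{0,1\}^V).
\]
A \emph{weight of degree $d'$} is a function $W(\xi)=w\,e(P(\xi))\prod_{i\in V}w_i(\xi_i)$, where the constant $w$ and the functions $w_i$ are $1$-bounded, and $P$ is a real polynomial of degree at most $d'$. If $d'\le1$, we may take $P=0$.

For each good $b$, choose two uniformly random $R$-element subsets $\sigma_b,\sigma_b'$ of $V_b$, all choices being independent. Let $U_b$ be their symmetric difference, and put $U=\bigcup_bU_b$. We write $\xi\oplus U$ for the result of flipping the coordinates of $\xi$ in $U$. With $\sigma=\bigcup_b\sigma_b$, every function $\Psi$ on $\{0,1\}^V$ satisfies
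\begin{equation}\label{eq:vdc}
 \abs{\EE_\xi\Psi(\xi)}^2\le\EE_\xi\abs{\EE_\sigma\Psi(\xi\oplus\sigma)}^2=\EE_U\EE_\xi\Psi(\xi\oplus U)\overline{\Psi(\xi)}.
\end{equation}
The \emph{sparse difference} of the cube is the random integer
\[
 h=S(\xi\oplus U)-S(\xi)=\sum_{i\in U}(1-2\xi_i)v_i,
\]
where $\xi$ is uniform and independent of $U$.

The next lemma expresses the gain of entropy described in the introduction. Each flipped digit contributes a factor $O(\eta)$, rather than just a fixed factor below $1$. Its proof contains a bound for elementary symmetric polynomials, related to those in \cite{GY}.

\begin{lemma}\label{lem:factor}
Consider a cube of width at least $\gamma KD/2$. Let $\mu(\theta)$ denote either $\EE e(\theta h)$, or $\EE_\xi W(\xi)e(\theta S(\xi))$ for a weight $W$ of degree $1$. Then there are $1$-bounded numbers $z_i$ such that for all real $\theta$ we have $\abs{\mu(\theta)}\le B^{-6rn(\theta)}$, where $n(\theta)$ is the number of good sectors $b$ with
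\begin{equation}\label{eq:balanced}
 \abs{\EE_{i\in V_b}z_ie(\theta v_i)}\le2\eta.
\end{equation}
\end{lemma}

\begin{proof}
In both cases $\abs{\mu(\theta)}$ is at most a product of $1$-bounded factors, one for each good sector. We show that \eqref{eq:balanced} makes the factor of $b$ at most $B^{-6r}$. Put $n=\abs{V_b}$.

In the second case take $z_i=\overline{w_i(0)}w_i(1)$. By the inequality of arithmetic and geometric means, the factor satisfies
\[
 \prod_{i\in V_b}\frac{\abs{w_i(0)+w_i(1)e(\theta v_i)}}2
 \le\prod_{i\in V_b}\Big(\frac{1+\Re z_ie(\theta v_i)}2\Big)^{1/2}\le\Big(\frac34\Big)^{n/2}\le B^{-6r}.
\]

In the first case take $z_i=1$. The factor is $\abs{\EE\prod_{i\in U_b}c_i}$, where $c_i=\cos2\pi\theta v_i$ and $\abs{\sum_ic_i}\le2\eta n$. Note that $2R/n\le1/(7K)\le\eta^2$. The probability that $\abs{\sigma_b\cap\sigma_b'}>R/2$ is at most $2^R(R/n)^{R/2}\le(2\eta)^R$. Otherwise $a=\abs{U_b}$ lies in $[R,2R]$. Given $a$, the set $U_b$ is a uniformly random $a$-element subset of $V_b$. The conditional expectation is therefore $\binom na^{-1}$ times the coefficient of $z^a$ in $\prod_{i\in V_b}(1+zc_i)$. On the circle $\abs{z}=a/(\eta n)$, the inequality $\abs{1+w}\le\exp(\Re w+\abs{w}^2/2)$ gives
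\[
 \prod_{i\in V_b}\abs{1+zc_i}\le\exp\Big(2a+\frac{a^2}{2\eta^2n}\Big)\le e^{3a}.
\]
By Cauchy's estimate and $\binom na\ge(n/a)^a$, the conditional expectation has modulus at most $(e^3\eta)^a\le(21\eta)^R$. So the factor is at most $2(21\eta)^R\le B^{-6r}$.
\end{proof}

For a set $\cJ$ of blocks, let $\mathcal N(\cJ)$ be the set of integer vectors $\nu=(\nu_{t,j})_{t\le r,\,j\in\cJ}$ with $\abs{\nu_{t,j}}\le ZM_{t,j}$, and put
\[
 \theta_\nu=\sum_{t,j}\frac{\nu_{t,j}}{Q_{t,j+1}}.
\]

\begin{proposition}\label{prop:l1}
Let $\mu$ be as in Lemma \ref{lem:factor}, and let $\cJ$ be a set of good blocks. Then
\[
 \sum_{\nu\in\mathcal N(\cJ)}\abs{\mu(\theta_\nu)}\le
 \begin{cases}
 C^{\abs{\cJ}}&\text{if $\cJ$ lies in one residue class modulo $k$,}\\
 D^{C\abs{\cJ}}&\text{if $\cJ$ lies in two residue classes modulo $k$.}
 \end{cases}
\]
\end{proposition}

\begin{proof}
The sectors which meet $\cJ$ lie in at most two residue classes modulo $7$. So they avoid three consecutive classes $g-1,g,g+1$. In this proof $b$ runs over the sectors congruent to $g$ modulo $7$. Let $\cJ_b$ be the part of $\cJ$ in the sectors $b-5,\dots,b-2$. These sets partition $\cJ$, and each contains at most one block from any residue class modulo $k$. We discard those $b$ for which $\cJ_b$ is empty. The remaining ones are good. Write $\nu=(\nu_b)_b$ with $\nu_b\in\mathcal N(\cJ_b)$, so that $\theta_\nu=\sum_b\theta_{\nu_b}$.

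If $b'>b$, then the blocks of $\cJ_{b'}$ lie in the sectors from $b+2$ upwards. By \eqref{eq:M}, for $i\in V_b$ we have
\[
 \sum_{b'>b}\abs{\theta_{\nu_{b'}}}v_i\ll u_{(b+1)KD}\sum_t\sum_{j\ge(b+2)K}\frac Z{Q_{t,j}}\ll ZB^{-K/2}.
\]
For large $D$ the left side is below $\eta/(2\pi)$. So Lemma \ref{lem:factor} gives $\abs{\mu(\theta_\nu)}\le\prod_b(B^{-6r}+\chi_b)$, where $\chi_b$ is the indicator of the condition
\begin{equation}\label{eq:large}
 \abs{\EE_{i\in V_b}z_i'e(\theta_{\nu_b}v_i)}>\eta,\qquad z_i'=z_ie\Big(v_i\sum_{b'<b}\theta_{\nu_{b'}}\Big).
\end{equation}
The factor indexed by $b$ involves only those $\nu_{b'}$ with $b'\le b$. We may therefore sum over the $\nu_b$ one at a time, in decreasing order of $b$. Since $\abs{\mathcal N(\cJ_b)}\le(2ZB^2+1)^{2r}\le B^{6r}$, it remains to count the $\nu_b$ which satisfy \eqref{eq:large}, for arbitrary fixed $1$-bounded $z_i'$.

Call two elements of $\mathcal N(\cJ_b)$ equivalent if they give the same value of $\sum_{j\in\cJ_b}\nu_{t,j}/Q_{t,j+1}$ for each $t$. If $\abs{\cJ_b}=1$, the classes are singletons. If $\cJ_b=\{j,j'\}$ with $j<j'$, then a class determines each $\nu_{t,j'}$ modulo $M_{t,j'}$, and so has at most $(2Z+1)^r$ elements.

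Suppose that $T\ge1$ inequivalent elements satisfy \eqref{eq:large}. Consider the corresponding vectors $(e(a_b\theta_{\nu_b}u_i))_{i\in I_b}$, with the inner product given by averaging over $I_b$. They are unit vectors. Their mutual inner products are at most $\e$ in modulus, because $b$ is $\e$-transversal and $2HZB^2\le B^3$. Each has inner product at least $\eta\gamma/2$ in modulus with the vector $\overline{z'}1_{V_b}$, whose norm is at most $1$. Multiplying them by suitable unimodular constants and adding, we get
\[
 (T\eta\gamma/2)^2\le T+\e T^2.
\]
By the choice of $\e$, this gives $T\le1/\e$. So the sum over $\nu_b$ is $O(1)$ in the first case of the proposition, and $O(Z^r)$ in the second.
\end{proof}

We can now prove an inequality of generalised von Neumann type.

\begin{proposition}\label{prop:vN}
Suppose that there are at most $J$ good blocks. Consider a cube of width at least $\gamma KD$ and a weight $W$ of degree $d$. For each $t$ and each good block $j$, let $g_{t,j}$ be a $1$-bounded trigonometric polynomial of degree at most $D^2M_{t,j}$. Let $\cJ_0$ be the set of good blocks in any one residue class modulo $k$. Then
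\[
 \Big|\EE_\xi W(\xi)\prod_{t,j}g_{t,j}\Big(\frac{S(\xi)}{Q_{t,j+1}}\Big)\Big|\le D^{CJ}\prod_{j\in\cJ_0}\norm{g_{1,j}}_{U^{k+1}(\TT)}.
\]
\end{proposition}

\begin{proof}
Let $\cJ_1,\dots,\cJ_{k-1}$ be the sets of good blocks in the other residue classes. Put
\[
 G_l(n)=\prod_t\prod_{j\in\cJ_l}g_{t,j}\Big(\frac n{Q_{t,j+1}}\Big),\qquad
 \Theta_l(n)=\prod_t\prod_{j\in\cJ_l}2\Phi_{ZM_{t,j}}\Big(\frac n{Q_{t,j+1}}\Big)\ge0.
\]

We define random cubes $S_l$, weights $W_l$ and integers $h_l$ for $1\le l<k$, starting from $S_0=S$ and $W_0=W$. At step $l$ we sample the set $U$ belonging to the cube $S_{l-1}$, together with the coordinates $\xi_i$ for $i\in U$. These determine the sparse difference, which we call $h_l$. The cube $S_l$ is $S_{l-1}$ regarded as a function of the remaining coordinates, and
\[
 W_l=W_{l-1}(\xi\oplus U)\overline{W_{l-1}(\xi)}
\]
is regarded in the same way. Each step reduces the width by at most $2R$, and $2Rk\le\gamma KD/2$. So Proposition \ref{prop:l1} applies to all these cubes. Each step also lowers the degree of the weight, unless it is already $0$, because the monomials which involve no coordinate from $U$ cancel. In particular, $W_{k-1}$ is a weight of degree $1$.

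Let $\EE_l$ denote expectation over the choices at step $l$, given all earlier choices. The Fourier coefficients of a non-negative trigonometric polynomial are bounded by its integral. Hence, for any non-negative trigonometric polynomials $P_j$ of degree at most $ZM_{1,j}$, Proposition \ref{prop:l1} with $\cJ=\cJ_0\cup\cJ_l$ gives
\begin{equation}\label{eq:upper}
 \EE\nolimits_l\,\Theta_l(h_l)\prod_{j\in\cJ_0}P_j\Big(\frac{h_l}{Q_{1,j+1}}\Big)\le D^{CJ}\prod_{j\in\cJ_0}\int_\TT P_j.
\end{equation}

For $0\le l<k$ put
\[
 T_l=\Big|\EE_\xi W_l(\xi)\,\big(\Delta_{h_1}\cdots\Delta_{h_l}(G_0G_{l+1}\cdots G_{k-1})\big)(S_l(\xi))\Big|.
\]
We have to bound $T_0$. We claim that
\begin{equation}\label{eq:step}
 T_{l-1}^2\le\EE\nolimits_l\,\Theta_l(h_l)T_l.
\end{equation}
Indeed, $\Delta_{h_1}\cdots\Delta_{h_{l-1}}G_l$ has the same product form as $G_l$, with $1$-bounded factors of degree at most $ZM_{t,j}/2$. Expanding each factor and applying Parseval's identity to it, we write this function as
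\[
 \sum_\nu c_\nu e(\theta_\nu n),\qquad\sum_\nu\abs{c_\nu}^2\le1,
\]
where $\nu$ runs over the elements of $\mathcal N(\cJ_l)$ with $\abs{\nu_{t,j}}\le ZM_{t,j}/2$. Also $\Theta_l(n)=\sum_{\nu\in\mathcal N(\cJ_l)}\omega_\nu e(\theta_\nu n)$, where all $\omega_\nu$ are non-negative and $\omega_\nu\ge1$ in the range just described. Let $\Psi(\xi)$ be the product of all the other factors in $T_{l-1}$. The Cauchy--Schwarz inequality and \eqref{eq:vdc} yield
\[
 T_{l-1}^2\le\sum_\nu\omega_\nu\abs{\EE_\xi\Psi(\xi)e(\theta_\nu S_{l-1}(\xi))}^2
 \le\EE_U\EE_\xi\Theta_l(h_l)\Psi(\xi\oplus U)\overline{\Psi(\xi)}.
\]
Averaging first over the coordinates outside $U$, we obtain \eqref{eq:step}.

Write $\Omega_l=\Theta_1(h_1)\cdots\Theta_l(h_l)$, with $\Omega_0=1$. By \eqref{eq:upper} with all $P_j=1$, we have $\EE\Omega_l\le D^{CJ}$. The Cauchy--Schwarz inequality and \eqref{eq:step} give $(\EE\Omega_{l-1}T_{l-1})^2\le D^{CJ}\EE\Omega_lT_l$. Iterating this and then using H\"older's inequality, we get
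\begin{equation}\label{eq:iterated}
 T_0^{2^{k+1}}\le D^{CJ}\,\EE\Omega_{k-1}T_{k-1}^4.
\end{equation}

Only the class $\cJ_0$ is left in $T_{k-1}$. Expand its factors into Fourier series and apply Proposition \ref{prop:l1} to the cube $S_{k-1}$ and the weight $W_{k-1}$. Bound the Fourier coefficients by the $U^2$ norm for $t=1$, and by $1$ for $t>1$. This gives
\[
 T_{k-1}^4\le C^J\prod_{j\in\cJ_0}P_j\Big(\frac{h_1}{Q_{1,j+1}},\dots,\frac{h_{k-1}}{Q_{1,j+1}}\Big),
\]
where
\[
 P_j(y_1,\dots,y_{k-1})=\norm{\Delta_{y_1}\cdots\Delta_{y_{k-1}}g_{1,j}}_{U^2(\TT)}^4.
\]
The function $P_j$ is a non-negative trigonometric polynomial of degree at most $2^kD^2M_{1,j}=ZM_{1,j}$ in each variable. This remains true after integrating out some of the variables. So we may apply \eqref{eq:upper} for $l=k-1,\dots,1$ in turn, and we find that
\[
 \EE\Omega_{k-1}T_{k-1}^4\le D^{CJ}\prod_{j\in\cJ_0}\int_{\TT^{k-1}}P_j
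 =D^{CJ}\prod_{j\in\cJ_0}\norm{g_{1,j}}_{U^{k+1}(\TT)}^{2^{k+1}}.
\]
Together with \eqref{eq:iterated}, this proves the proposition.
\end{proof}

\section{Proof of the main estimate}

Let $X_i$, $m$, $P$ and $w_i$ be as in Theorem \ref{thm:C}. Write
\[
 S=m+\sum_{i<L}X_iu_i,\qquad W=e(P(X_0,\dots,X_{L-1}))\prod_{i<L}w_i(X_i),\qquad J=\lceil L/D\rceil+2.
\]
We first treat products of arbitrary functions of the blocks.

\begin{proposition}\label{prop:blocks}
Let $c_0\in(0,1)$ and $A>0$, and assume that \eqref{eq:spread} fails for at most $\kappa L$ indices, where $\kappa=c_0^2/(300rk)$. Let $D$ be large in terms of $c_0$ and $A$, and let $L$ be large in terms of $D$. Let $\varphi_{t,j}\colon[M_{t,j}]\to\CC$, for $t\le r$ and $j<J$, be $1$-bounded. Suppose that
\begin{equation}\label{eq:uniform}
 \norm{\varphi_{1,j}}_{U^{k+1}[M_{1,j}]}\le B^{-c_0}
\end{equation}
for at least $c_0J$ values of $j$. Then
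\[
 \Big|\EE\,W\prod_{t\le r}\prod_{j<J}\varphi_{t,j}(\pi_{t,j}(S))\Big|\le3e^{-AJ}.
\]
\end{proposition}

\begin{proof}
We begin by passing to a cube. If \eqref{eq:spread} holds for $i$, then $X_i$ has two values which are each taken with probability at least $\alpha/H$. So we can generate $X_i$ as follows. With probability $\alpha/H$ we declare $i$ \emph{free} and choose between these two values by a fair coin $\xi_i$. Otherwise we sample $X_i$ from a suitable complementary distribution. The indices which violate \eqref{eq:spread} are never free.

Consider the sectors with $I_b\subset[L]$. In all but $2\kappa J/K$ of them, at least half of the indices satisfy \eqref{eq:spread}. By Chernoff's bound, such a sector has fewer than $\alpha KD/(4H)$ free indices with probability at most $\exp(-\alpha KD/(16H))$. These events are independent. So the probability that more than $\kappa J/K$ of them occur is at most
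\[
 2^J\exp(-\alpha\kappa DJ/(16H))\le e^{-AJ}.
\]
We exclude this event and condition on the set of free indices.

Declare a sector good if $I_b\subset[L]$, it is $\e$-transversal, and it has at least $\alpha KD/(4H)$ free indices. By Proposition \ref{prop:transversal}, at most $4\kappa J/K+O(1)$ of the sectors $b\le J/K+5$ are not good. Hence all but at most $20\kappa J$ of the blocks $j<J$ are good. No block $j\ge J$ is good. In each good sector choose a set $V_b$ of at least $\gamma KD$ free indices for which the two possible values of $X_i$ differ by the same amount $a_b$. Condition on all $X_i$ with $i\notin\bigcup_bV_b$. Then $S=S(\xi)$ is a cube of width at least $\gamma KD$, and $W$ is a weight of degree $d$. It suffices to bound the conditional expectation by $2e^{-AJ}$.

Next we smooth the good blocks. We have $\varphi_{t,j}(\pi_{t,j}(S))=\varphi_{t,j}^*(S/Q_{t,j+1})$. For good $j$, write $\varphi_{t,j}^*=\tilde\varphi_{t,j}+\psi_{t,j}$ with $\tilde\varphi_{t,j}$ as in Lemma \ref{lem:smooth}, and multiply out. The resulting terms are indexed by the set $E$ of pairs $(t,j)$ at which $\psi_{t,j}$ is chosen.

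Suppose that $\abs{E}>\kappa J$. Then there are an index $t$ and a set $\cJ$ of at least $\kappa J/(rk)$ blocks, all congruent modulo $k$, such that $\{t\}\times\cJ\subset E$. The majorant in \eqref{eq:error} is a trigonometric polynomial of degree at most $DM$ with coefficients $O(1/D)$. So the first case of Proposition \ref{prop:l1}, with the weight $1$, gives
\[
 \EE_\xi\prod_{j\in\cJ}\abs{\psi_{t,j}(S(\xi)/Q_{t,j+1})}\le(C/D)^{\abs{\cJ}}.
\]
All the other factors are bounded by $2$. Thus these terms contribute at most $4^{rJ}(C/D)^{\kappa J/(rk)}\le e^{-AJ}$ in total.

In the terms with $\abs{E}\le\kappa J$, substitute $\psi_{t,j}=\varphi_{t,j}^*-\tilde\varphi_{t,j}$ and multiply out again. We obtain at most $3^{rJ}$ products, with signs. In each product and for each $t$, at most $21\kappa J$ factors are of the form $\varphi_{t,j}^*$, and the others are of the form $\tilde\varphi_{t,j}$ with $j$ good. By Lemma \ref{lem:sharp}, the product of all the factors of the first kind equals $\sum_\theta c_\theta e(\theta S)$, where
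\[
 \sum_\theta\abs{c_\theta}\le(CB^2D/\kappa)^{21r\kappa J}\le B^{63r\kappa J}.
\]
Each function $We(\theta S)$ is again a weight of degree $d$.

At least $c_0J/2$ of the blocks which satisfy \eqref{eq:uniform} carry the factor $\tilde\varphi_{1,j}$, and at least $c_0J/(2k)$ of them lie in a single residue class modulo $k$. Apply Proposition \ref{prop:vN} to this class, with $g_{t,j}=\tilde\varphi_{t,j}$ where this factor is present and $g_{t,j}=1$ elsewhere. By \eqref{eq:transfer}, the total contribution is at most
\[
 3^{rJ}B^{63r\kappa J}D^{CJ}\big(CB^{-c_0}\big)^{c_0J/(2k)}\le\Big(D^{C}\lambda^{-c_0^2D/(4k)}\Big)^J.
\]
This is at most $e^{-AJ}$ when $D$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We claim that, on the set of possible values of $S$, each $f_t$ is a linear combination of products $\prod_{j<J}\varphi_{t,j}\circ\pi_{t,j}$ of $1$-bounded functions, with coefficients of total modulus at most $C^J$. We also claim that for $t=1$ each product satisfies the hypothesis of Proposition \ref{prop:blocks}, with $c_0$ independent of $D$, once $D$ and $L$ are large. Given this, the expectation in the theorem is at most $3C^{rJ}e^{-AJ}$. We take $A=1+r\log C$ and then fix $D$. The resulting bound is $3e^{-J}\le3e^{-L/D}$ for all large $L$, as required.

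To prove the claims, fix $t$ and drop it from the notation. We have
\[
 0\le S-m\le H\sum_{i<L}u_i<Q_{J-1}.
\]
So $\floor{S/Q_{J-1}}$ takes at most two values, which are consecutive, and it is determined by $\pi_{J-1}(S)$. We may therefore let the last factor be any $1$-bounded function of $\floor{S/Q_{J-1}}$.

Suppose first that $f$ is $q$-multiplicative. Then a single product suffices, with $\varphi_j(a)=f(Q_ja)$ for $j<J-1$. Assume in addition that \eqref{eq:gelfond} holds. With $\hat\varphi_j(y)=\EE_{a<M_j}\varphi_j(a)e(ay)$, we have
\[
 \EE_{n<Q_{J-1}}f(n)e(n\theta)=\prod_{j<J-1}\hat\varphi_j(Q_j\theta).
\]
Interpolation with the Dirichlet kernel shows that every coset of $M_j^{-1}\ZZ$ contains a point where $\abs{\hat\varphi_j}\gg\norm{\hat\varphi_j}_\infty/\log M_j$. Once $Q_{j+1}\theta$ has been chosen modulo $1$, the value of $Q_j\theta$ is free to range over such a coset. Choosing these values in decreasing order of $j$ and using \eqref{eq:gelfond} and \eqref{eq:M}, we get
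\[
 \prod_{j<J-1}\norm{\hat\varphi_j}_\infty\le(CD)^JQ_{J-1}^{-c}\le B^{-cJ/3}.
\]
By Parseval's identity each factor is at least $M_j^{-1/2}\ge B^{-1}$. Hence at least $cJ/6$ of the factors are at most $B^{-c/6}$. The sequence $a\mapsto f(Q_ja)$ is $q$-multiplicative. So \eqref{eq:U2} and Theorem \ref{thm:FK} give \eqref{eq:uniform} for these $j$, with a suitable $c_0\le c/6$.

Suppose now that $f$ is $q$-automatic. Write $\langle w\rangle$ for the integer represented by a word $w$ of digits, with leading zeros allowed. Take a representation $f(\langle w\rangle)=\mathbf a\,\mathbf M(w)\,\mathbf b$ of minimal dimension, where $\mathbf M$ is a homomorphism from words to square matrices. By minimality, the rows $\mathbf a\mathbf M(x)$ span the whole space, and so do the columns $\mathbf M(y)\mathbf b$. Each entry of $\mathbf M(w)$ is therefore a fixed linear combination of the numbers $f(\langle xwy\rangle)$, for finitely many words $x,y$. In particular, the entries are bounded. Cutting the expansion of $S$ into blocks and expanding the matrix product gives the first claim. For $j<J-1$, each $\varphi_j$ is a bounded linear combination of the functions
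\[
 a\mapsto f\big(q^{\abs{y}}(\langle x\rangle M_j+a)+\langle y\rangle\big)\qquad(a\in[M_j]),
\]
where $\abs{y}$ is the length of $y$. These are restrictions of $f$ to progressions of length $M_j$ inside $[CM_j]$. If $f$ is of Gelfond type, then Theorem \ref{thm:BKM} and \eqref{eq:M} give \eqref{eq:uniform} for all $j<J-1$, with a suitable $c_0$.
\end{proof}

\section{Applications and further directions}

\subsection*{Automatic sets}
A random element of an automatic set has independent digits once its path through the automaton is known. This is how Theorem \ref{thm:C} applies.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take an automaton for $\cA$ which reads the most significant digit first and ignores leading zeros. After replacing $p$ by a power of $p$, we may assume that each strongly connected component which contains a cycle has a primitive adjacency matrix. Call a component \emph{large} if its spectral radius exceeds $1$. Every other component is a single state with at most one loop. After passing to a further power, we may assume that any ordered pair of states in a large component is joined by at least two edges.

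Split $[N]$ into $O(\log N)$ intervals $m+[p^L]$ with $p^L\mid m$. The elements of $\cA$ in such an interval correspond to the words of length $L$ accepted from a certain state. Let $Y$ be their number. If no accepting path from this state meets a large component, then $Y\ll(\log N)^{O(1)}$. Otherwise, let $\varrho>1$ be the greatest spectral radius of a component on such a path. By primitivity, $Y\gg\varrho^L$ for large $L$.

Let $\kappa$ be given by Theorem \ref{thm:C} for $u_i=p^i$, $H=p$ and $\alpha=1/2$. A path changes its component only $O(1)$ times. So at most $L^{O(1)}\varrho^{(1-\kappa)L}$ of our words use more than $\kappa L$ edges which do not lie within a large component. Group the other words according to their sequence of states. For a uniformly random word in one group, the digits are independent, and all but $\kappa L$ of them are uniformly distributed on at least two values. Moreover, $P(m+\sum_iX_ip^i)$ is a polynomial of degree at most $d$ in the digits. So Theorem \ref{thm:C} applies to each group.

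Thus, in this case, the sum of $f(n)e(P(n))$ over the elements of $\cA$ in the interval is $\ll e^{-cL}Y\le Y^{1-c'}$, for some $c>0$ and $c'\in(0,1)$. Altogether,
\[
 \sum_{n\in\cA\cap[N]}f(n)e(P(n))\ll\abs{\cA\cap[N]}^{1-c'}\log N+(\log N)^{O(1)}.
\]
The theorem follows, because $\cA$ has positive dimension.
\end{proof}

By \cite[Thm.~C]{BKM}, any automatic sequence is the sum of an automatic sequence of Gelfond type and a structured part, built from periodic and synchronising sequences. Theorem \ref{thm:B} shows that, up to a power saving error, the structured part alone determines the average of a $q$-automatic sequence over $\cA\cap[N]$.

\subsection*{Sums of digits}
The remaining statement on digit sums is now immediate.

\begin{proof}[Proof of Theorem \ref{thm:A}]
The set $\cC$ is $p$-automatic and has positive dimension. Detect the congruences by the characters $\prod_te(b_ts_{q_t}(n)/m_t)$ with $b_t\in[m_t]$. The trivial character gives the main term. If some $b_t$ is non-zero, then $(q_t-1)b_t/m_t\notin\ZZ$, so the corresponding factor is of Gelfond type. After reordering the bases, we apply Theorem \ref{thm:B}.
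\end{proof}

In the same way, Weyl's criterion shows that $(\alpha_ts_{q_t}(n))_{t\le r}$, for $n\in\cC$, is equidistributed in $\TT^r$ whenever all the $\alpha_t$ are irrational. The weights in Theorem \ref{thm:C} also give access to thin sets which are not automatic.

\begin{corollary}
Let $p$, $q_t$ and $m_t$ be as in Theorem \ref{thm:A}, and let $\delta>0$. Uniformly for integers $\ell\in[\delta L,(p-1-\delta)L]$, the vector $(s_{q_t}(n)\bmod m_t)_{t\le r}$ takes each value with frequency $1/(m_1\cdots m_r)+O(e^{-cL})$ on the set $\{n<p^L:s_p(n)=\ell\}$, for some $c>0$.
\end{corollary}

\begin{proof}
Let the digits $X_i\in[p]$ be independent, with $\PP(X_i=a)$ proportional to $z^a$. Choose $z>0$ so that their mean is $\ell/L$. Then $z$ stays in a compact subset of $(0,\infty)$, so \eqref{eq:spread} holds with a fixed $\alpha$. By the local limit theorem, the event $\sum_iX_i=\ell$ has probability $\gg L^{-1/2}$. Conditioned on it, $\sum_iX_ip^i$ is uniform on the set in question. The indicator of the event is $\int_0^1e(y(\sum_iX_i-\ell))\,dy$. It remains to apply Theorem \ref{thm:C} for each $y$ and each non-trivial character.
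\end{proof}

\subsection*{Ergodic averages}
The passage from a power saving to almost everywhere convergence is standard, and we include it for completeness.

\begin{proof}[Proof of Theorem \ref{thm:D}]
We may assume that $\rho\le2$ and $\abs{f}\le1$. Let $n_1<n_2<\cdots$ be the elements of $\cA$, and put $F_M=M^{-1}\sum_{i\le M}f(n_i)F\circ T^{P(n_i)}$. By Theorem \ref{thm:B} and the spectral theorem, the map $F\mapsto F_M$ has norm $O(M^{-c})$ on $L^2$. It is a contraction on $L^1$, so interpolation gives $\norm{F_M}_\rho\ll M^{-c'}$ for some $c'>0$. Take $M_a=a^g$, where $g\ge1/c'$ is an integer. For $M_a\le M<M_{a+1}$,
\[
 \abs{F_M}\le\abs{F_{M_a}}+\frac1{M_a}\sum_{M_a<i\le M_{a+1}}\abs{F}\circ T^{P(n_i)}.
\]
The right side has $L^\rho$ norm $O(1/a)$. Since $\sum_aa^{-\rho}<\infty$, it tends to $0$ almost everywhere.
\end{proof}

\subsection*{Other thin sets}
Our method needs the number of free digits to be proportional to the length of the expansion. It says nothing about automatic sets of dimension $0$, where one meets the notoriously difficult question of the parity of $s_2(3^n)$. It also uses the additive structure of the Cantor set in an essential way. For a polynomial image of the set, the number of frequencies in a block grows polynomially in the exponent with each differencing step, and a gain of $\log k$ cannot compensate for this. We nevertheless expect the following.

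\begin{conjecture}
Let $\cA$ and $f$ be as in Theorem \ref{thm:B}, and let $P$ be a non-constant polynomial with $P(\NN_0)\subset\NN_0$. Then $\EE_{n\in\cA\cap[N]}f(P(n))\to0$ as $N\to\infty$.
\end{conjecture}

\end{document}
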